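\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\zb}{{\bar z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Weierstrass formula for Willmore two-spheres]{A Weierstrass formula for all Willmore two-spheres in $S^n$ and the quantization of their energy}
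\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

We show that all Willmore two-spheres in $S^n$ are given by one algebraic formula. Its data are a rational isotropic curve in $\C^n$ and $k\le n/2-1$ arbitrary rational functions. All such data produce Willmore surfaces, and we determine which of them produce immersed spheres. We identify the Willmore energy with the degree of a rational curve and deduce that it is a multiple of $4\pi$, as conjectured by Ma, Wang and Wang. Among the spheres which need $k$ functions and are not totally isotropic, the least energy is $4\pi(k+1)(k+4)$.\\

{\bf Keywords:} Willmore two-spheres; Weierstrass formula; finite uniton type; isotropic curves; energy quantization.\\

MSC(2020): 53A31; 53A10; 53C43; 58E20

\section{Introduction}

A closed surface $y:M\to S^n$ is called Willmore if it is critical for the M\"obius invariant energy
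\[\WW(y)=\int_M(|H|^2+1)\,\dd A .\]
Throughout, a Willmore two-sphere is a conformal Willmore immersion of $S^2$.

Bryant \cite{Bryant} proved that the Willmore two-spheres in $S^3$ come from minimal surfaces in $\R^3$ with planar ends. In $S^4$ one has to add the twistor projections of rational curves in $\C P^3$ (\cite{Ejiri}, \cite{Musso}, \cite{Montiel}). In both cases the surface is obtained from a rational curve by an algebraic formula, and its energy is a multiple of $4\pi$. Ejiri \cite{Ejiri} extended the classification to those spheres in $S^n$ which have a dual surface. Dorfmeister and Wang \cite{DW1} found a sphere in $S^6$ which has none.

Two general results are known. Using \cite{DPW} and \cite{BG}, Wang \cite[Theorem 3.1]{Wang} gave a list of $m-1$ shapes for the normalized potential of a Willmore two-sphere in $S^{2m-2}$. This classification is coarse. A potential in the list may have no meromorphic frame, and it may belong to no surface. When there is a surface, it has to be found by an Iwasawa decomposition, which was carried out for the totally isotropic case in $S^6$ in \cite{Wang4}.

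The second result is due to Ma, Pedit and Wang \cite[Theorem 1.1]{MPW}, following the case $n=5$ in \cite{MWW}. They proved that a Willmore two-sphere is the projection of a special twistor curve, or a Euclidean minimal surface, or the end of a chain of adjoint transforms \cite{Ma} starting from an isotropic minimal surface. Each transform in such a chain depends on a solution of a Riccati equation and may create branch points. Their theorem does not say which chains end in an immersion, and it does not give the energy. It is shown in \cite[Section 1]{MWW}, from an observation of Burstall and \cite{BR}, that the energy lies in $2\pi\mathbb Z$. It is conjectured there that it lies in $4\pi\mathbb Z$.\\

The purpose of this paper is to replace these necessary conditions by an explicit parametrization. We prove the following for every $n\ge3$.
\begin{enumerate}
\item After a stereographic projection, every Willmore two-sphere is
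\[x=2\re\big(f+a_1f'+\dots+a_kf^{(k)}\big),\]
where $f$ is a rational isotropic curve and the $a_j$ solve an explicit real linear system containing $k$ arbitrary rational functions. Conversely, all such data give Willmore surfaces (Theorem \ref{thm-main}). The formula covers the three cases of \cite{MPW} at once. It involves no integration, residue condition or loop group factorization.
\item We give a necessary and sufficient condition for the data to define an immersion of $S^2$, and we compute the energy (Theorem \ref{thm-sphere}). This proves the conjecture of \cite{MWW}.
\item For spheres which are not totally isotropic we find the least energy for each $k$ (Theorems \ref{thm-bound} and \ref{thm-example}). In particular, the least energy of a Willmore two-sphere in $S^n$, $n\ge5$, which is neither totally isotropic nor a Euclidean minimal surface is $40\pi$.
\end{enumerate}

The proofs use the extended solutions of Uhlenbeck \cite{Uh} and the Grassmannian model of Segal \cite{Segal}. They do not use the classifications in \cite{Wang} or \cite{MPW}. To a Willmore surface we attach a holomorphic curve of self-dual lattices whose derivative has rank two. The rank condition keeps the whole curve next to one fixed lattice. This step is modelled on the reduction to canonical elements in \cite{BG}. The Lorentzian signature then puts the fixed lattice in a normal form, and the surface can be read off by linear algebra.

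Several other ingredients have earlier sources. Osculating flags of isotropic curves go back to Calabi \cite{Calabi}. For compact targets, the energy of a harmonic sphere is expressed by degrees in \cite{Segal} and \cite{BR}, and formulae without integration for harmonic maps into $O(n)$ are given in \cite{FSW}. For $k=1$ our formula gives the adjoint transforms of superconformal minimal surfaces. These were described, with immersion criteria, in \cite{MWW}, and they include the pedal surfaces of \cite{DV}.\\

Section 2 fixes notation and recalls the background. Section 3 states the classification and derives the energy bounds and the examples. Section 4 contains the proofs of the two main theorems.

\section{Background on Willmore surfaces and loop groups}

\subsection{Willmore surfaces and the conformal Gauss map}

We regard $S^n$ as the projective light cone of $\R^{n+2}_1$ and extend the inner product complex bilinearly to $\C^{n+2}$. Fix a real basis $p,\epsilon_1,\dots,\epsilon_n,q$ whose only non-zero inner products are
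\begin{equation}\label{eq-gram}
\la \epsilon_i,\epsilon_i\ra=1,\qquad \la p,q\ra=-1 .
\end{equation}
The $\epsilon_i$ span $\R^n\subset\C^n$. For $w\in\C^n$ put $|w|^2=\la w,\bar w\ra$ and
\[\hat w=q+w+\tfrac12\la w,w\ra p .\]
The vectors $\hat w$ are exactly the null vectors whose inner product with $p$ is $-1$. For real $x$, the map $x\mapsto[\hat x]$ is the inverse stereographic projection.

We use the following facts from \cite{BPP}. Let $y$ be a conformal immersion and $z=u+iv$ a local coordinate. The canonical lift $Y$ is fixed by $\la Y_z,Y_\zb\ra=\frac12$. The conformal Gauss map is the bundle $V=\Span\{Y,Y_z,Y_\zb,Y_{z\zb}\}$, the complexification of a Lorentzian bundle. Let $N$ be the null section of $V$ with $\la N,Y\ra=-1$ and $\la N,Y_z\ra=\la N,Y_\zb\ra=0$. For sections $\psi$ of $V^\perp$, with normal connection $D$,
\begin{equation}\label{eq-structure}
\left\{\begin{aligned}
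Y_{zz}&=-\tfrac s2Y+\kappa,\\
Y_{z\zb}&=-\la\kappa,\bar\kappa\ra Y+\tfrac12N,\\
N_z&=-2\la\kappa,\bar\kappa\ra Y_z-sY_\zb+2D_\zb\kappa,\\
\psi_z&=D_z\psi+2\la\psi,D_\zb\kappa\ra Y-2\la\psi,\kappa\ra Y_\zb .
\end{aligned}\right.
\end{equation}
Here $s$ is the Schwarzian and $\kappa\in V^\perp$ is the conformal Hopf differential. The Codazzi equation says that
\[\tau=D_zD_z\bar\kappa+\tfrac s2\bar\kappa\]
is real. The surface is Willmore if and only if $\tau=0$, and this holds if and only if $V$ is a harmonic map. For an immersion of $S^2$,
\begin{equation}\label{eq-energy}
\WW(y)=4\pi+4\int_{S^2}\la\kappa,\bar\kappa\ra\,\dd u\,\dd v .
\end{equation}
One calls $y$ \emph{totally isotropic} if $\la\partial_z^iY,\partial_z^jY\ra=0$ for all $i,j\geq0$. This does not depend on the lift.

\subsection{Extended solutions and finite uniton type}

From now on $M$ is $S^2=\C\cup\{\infty\}$ or a simply connected domain in $\C$, and a prime denotes $\dd/\dd z$.

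Write $\dd=\mathcal D+B_z\dd z+B_\zb\dd\zb$, where $\mathcal D$ preserves $V$ and $V^\perp$ and $B$ exchanges them. If $y:M\to S^n$ is Willmore, the metric connections
\[\dd_\lambda=\mathcal D+\lambda^{-1}B_z\dd z+\lambda B_\zb\dd\zb,\qquad\lambda\in\C^*,\]
are flat (\cite{Uh}, \cite{DPW}). The \emph{extended solution} based at $z_0$ is the map $\Phi=\Phi_\lambda(z)$ into the complex orthogonal group with $\dd\circ\Phi=\Phi\circ\dd_\lambda$ and $\Phi_\lambda(z_0)=I$. Let $\rho(z)$ be $-1$ on $V(z)$ and $+1$ on $V^\perp(z)$. By uniqueness,
\begin{equation}\label{eq-sym}
\Phi_1=I,\qquad \overline{\Phi_{1/\bar\lambda}}=\Phi_\lambda,\qquad \Phi_{-\lambda}(z)=\rho(z_0)\Phi_\lambda(z)\rho(z).
\end{equation}
The image under $\Phi$ of the frame of $y$ satisfies \eqref{eq-structure} and its conjugate, with $\kappa,\bar\kappa$ replaced by $\lambda^{-1}\Phi\kappa,\lambda\Phi\bar\kappa$. The surfaces $[\Phi_\lambda Y]$, $|\lambda|=1$, form the associated family.

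We say that $y$ is of \emph{finite uniton type} if $\Phi$ is a Laurent polynomial in $\lambda$ of degree bounded independently of $z$. The next lemma is known (\cite{Uh}, \cite{DW2}). We include a short proof.

\begin{lemma}\label{lem-finite}
Every Willmore two-sphere is of finite uniton type.
\end{lemma}
\begin{proof}
Consider $T_\lambda\sigma=(\dd_\lambda^{0,1}\sigma,\sigma(z_0))$, from $C^{1,\alpha}(S^2,\C^{n+2})$ to the sum of the $C^{0,\alpha}$ forms of type $(0,1)$ and $\C^{n+2}$. The operator $T_1$ is invertible since the genus is zero. The difference $T_\lambda-T_1$ is $\lambda-1$ times a compact operator. By the analytic Fredholm theorem, $T_\lambda^{-1}$ is meromorphic on $\C$. Since $\Phi_\lambda^{-1}c=T_\lambda^{-1}(0,c)$ for $c\in\C^{n+2}$, the map $\Phi^{-1}$ has a pole of bounded order at $\lambda=0$. So has its adjoint $\Phi$. By \eqref{eq-sym} the same holds at $\infty$.
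\end{proof}

\section{Explicit classification of Willmore surfaces of finite uniton type}

\subsection{The general case}

\begin{definition}
\emph{Weierstrass data of order $k\ge0$} on $M$ consist of arbitrary meromorphic functions $g_1,\dots,g_k$ and a meromorphic curve $f:M\to\C^n$ with
\[f'\wedge\dots\wedge f^{(k+1)}\not\equiv0,\qquad \la f^{(j)},f^{(j)}\ra=0\quad(1\le j\le k+1).\]
\end{definition}

Let $M^\circ\subset M\cap\C$ be the set where the data have no pole and the wedge product is not zero. Its complement in $M$ is discrete. Define a skew matrix $(\beta_{ij})_{0\le i,j\le k}$, by induction on $j-i$, through
\begin{equation}\label{eq-beta}
\beta_{i-1,i}=g_i,\qquad \beta_{i,j+1}=\beta_{ij}'-\beta_{i+1,j}\quad(0\le i<j<k).
\end{equation}
On $M^\circ$ set
\begin{equation}\label{eq-x}
x=w+\bar w,\qquad w=f+\sum_{j=1}^ka_jf^{(j)},
\end{equation}
where the complex numbers $a_j$ are determined at each point by
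\begin{equation}\label{eq-linear}
\la\bar w,f^{(i)}\ra=\beta_{0i}+\sum_{j=1}^ka_j\beta_{ji},\qquad 1\le i\le k .
\end{equation}
This real linear system has a unique solution. Indeed, multiply the $i$-th homogeneous equation by $a_i$ and sum. Since $\beta$ is skew, the result is $|\sum a_jf^{(j)}|^2=0$.

If a meromorphic curve $F$ satisfies $\la F^{(j)},F^{(j)}\ra=0$ for $0\le j<m$, then repeated differentiation gives
\begin{equation}\label{eq-iso}
\la F^{(i)},F^{(j)}\ra=\begin{cases}0,&i+j<2m,\\ \pm\la F^{(m)},F^{(m)}\ra,&i+j=2m.\end{cases}
\end{equation}
This applies to $F=\hat f$ with $m=k+2$, because $\la\hat f^{(j)},\hat f^{(j)}\ra=\la f^{(j)},f^{(j)}\ra$ for $j\ge1$. Let
\[E_-\subset E\subset E_+\]
be the spans of the $\hat f^{(j)}$ with $0\le j\le k-1$, $0\le j\le k$ and $0\le j\le k+1$ respectively. Then $E_+$ is isotropic of dimension $k+2$, so $k\le n/2-1$. We view $\beta$ as the skew form on $E$ with $\beta(\hat f^{(i)},\hat f^{(j)})=\beta_{ij}$. The recursion in \eqref{eq-beta} is equivalent to
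\begin{equation}\label{eq-leibniz}
\beta(e,e_1)'=\beta(e',e_1)+\beta(e,e_1')
\end{equation}
for all meromorphic sections $e,e_1$ of $E_-$.

\begin{theorem}\label{thm-main}\
\begin{enumerate}
\item For any Weierstrass data, $x:M^\circ\to\R^n$ is real analytic, weakly conformal and non-constant. Near every point where $\dd x\ne0$, it is a Willmore immersion of finite uniton type, with associated family $x_\lambda=2\re(\lambda^{-1}w)$ up to M\"obius transformations. It is totally isotropic if and only if $f'$ takes values in a fixed isotropic subspace.
\item Conversely, let $y:M\to S^n$ be a conformal Willmore immersion of finite uniton type. Then there are Weierstrass data on $M$ such that, after a M\"obius transformation, $y=[\hat x]$ on $M^\circ$. In particular, every Willmore two-sphere is given by \eqref{eq-beta}--\eqref{eq-linear} with rational $f,g_1,\dots,g_k$.
\item The rank of the pairing between $E(z_1)$ and $E(z_2)$, for generic $z_1,z_2$, depends only on the M\"obius class of $x$ and not on the data.
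\end{enumerate}
\end{theorem}

The proof is given in Section 4.3. Different data may give the same surface. We call the least possible $k$ the \emph{order} of $y$.

\begin{remark}\
\begin{enumerate}
\item For $k=0$ we get the minimal surface $2\re f$. For $k=1$,
\begin{equation}\label{eq-k1}
x=2\re\Big(f+\frac{\bar g_1-\la f,\overline{f'}\ra}{|f'|^2}f'\Big).
\end{equation}
For $k=2$ the system \eqref{eq-linear} reads
\[\la\bar w,f'\ra=g_1-a_2g_2,\qquad\la\bar w,f''\ra=g_1'+a_1g_2 .\]
\item In $S^{2m-2}$ there are $m-1$ possible values of $k$, as many as there are shapes of potentials in \cite{Wang}. That list also includes harmonic maps which are not conformal Gauss maps. We do not consider those here.
\item The twistor case of \cite{MPW} is not a separate case of the theorem. It occurs when $2\re f$ is a holomorphic curve in some $\C^r=\R^{2r}$.
\end{enumerate}
\end{remark}

\subsection{Willmore two-spheres and their energy}

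For rational data and $z\in M^\circ$ put
\[L(z)=\{(e,v)\in E(z)\times\C^{n+2}\ |\ \la v,e_1\ra=\beta(e,e_1)\text{ for all }e_1\in E(z)\}.\]
This is an $(n+2)$-plane in $\C^{2n+4}$ with rational Pl\"ucker coordinates. So it extends to a holomorphic map $L$ from $S^2$ to the Grassmannian. Let $\deg L$ be its Pl\"ucker degree. In a local coordinate, its derivative is a linear map $\dd L(z):L(z)\to\C^{2n+4}/L(z)$. Define
\[\Sigma=\{[\hat w,\ \bar w+|w|^2p]\ |\ w\in\C^n\}\cup\{[0,p]\}\subset\C P^{2n+3}.\]

\begin{theorem}\label{thm-sphere}
Let rational Weierstrass data be given.
\begin{enumerate}
\item If $(p,0)\notin L(z)$, then $L(z)$ contains exactly one line $\ell(z)\in\Sigma$.
\item The map $[\hat x]$ extends to an immersion $y:S^2\to S^n$ if and only if
\[(p,0)\notin L(z)\quad\text{and}\quad \ell(z)\not\subset\ker \dd L(z)\qquad\text{for all }z\in S^2.\]
\item In that case $\WW(y)=2\pi\deg L$, and $\deg L$ is even.
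\end{enumerate}
\end{theorem}

The proof is given in Section 4.4. Together, the two theorems describe exactly the set of Willmore two-spheres in $S^n$. They also settle the conjecture of \cite{MWW}.

\begin{corollary}
The energy of a Willmore two-sphere in $S^n$ is a multiple of $4\pi$. It is at least $8\pi$ unless the sphere is round.
\end{corollary}
\begin{proof}
Combine Theorem \ref{thm-main}(2) with Theorem \ref{thm-sphere}(3). By \eqref{eq-energy}, $\WW=4\pi$ forces $\kappa\equiv0$.
\end{proof}

\begin{theorem}\label{thm-bound}
Let $y$ be a Willmore two-sphere of order $k$ in $S^n$ which is not totally isotropic. Then
\[n\ge2k+3\qquad\text{and}\qquad\WW(y)\ge4\pi(k+1)(k+4).\]
\end{theorem}
\begin{proof}
Let the values of $\hat f$ span a space of dimension $r+1\le n+2$. By Theorem \ref{thm-main}(1) and \eqref{eq-iso}, there is a least $m$ with $\la\hat f^{(m)},\hat f^{(m)}\ra\not\equiv0$, and $m\ge k+2$. By \eqref{eq-iso} the Gram matrix of $\hat f,\dots,\hat f^{(2m)}$ is generically invertible. So $r\ge2k+4$, and hence $n\ge 2k+3$.

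Extend $E$ holomorphically to $S^2$ and fix $z_1\in M^\circ$. Among the linear combinations of the components of $\hat f$ there are $k+1$ independent functions which vanish at $z_1$ to orders at least $r-k,\dots,r$. Their Wronskian is a non-zero Pl\"ucker coordinate of $E$. It vanishes at $z_1$ to order at least $(k+1)(r-k)$, while $\hat f\wedge\dots\wedge\hat f^{(k)}$ does not vanish there. Therefore
\[\deg E\ge(k+1)(r-k)\ge(k+1)(k+4).\]

By continuity, $0\oplus E^\perp\subset L\subset E\oplus\C^{n+2}$ on all of $S^2$. The induced bundle map $L/E^\perp\to E$ is generically invertible, and $c_1(E^\perp)=c_1(E)$. Hence $c_1(L)\le2c_1(E)$, that is, $\deg L\ge2\deg E$. Now apply Theorem \ref{thm-sphere}(3).
\end{proof}

\begin{remark}
For $n=3$ only $k=0$ occurs, which is Bryant's theorem. For $n=4$, a sphere which is not totally isotropic has $k=0$, as in \cite{Ejiri}, \cite{Musso}, \cite{Montiel}. For $n=5,6$ such a sphere is minimal or is given by \eqref{eq-k1}.
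\end{remark}

\subsection{Examples of least energy}

Both bounds in Theorem \ref{thm-bound} are sharp for every $k$.

\begin{theorem}\label{thm-example}
For every $k\ge0$ there is a Willmore two-sphere of order $k$ in $S^{2k+3}$ which is not totally isotropic and has energy $4\pi(k+1)(k+4)$. No open piece of it is given by data of order less than $k$.
\end{theorem}
\begin{proof}
Put $m=k+2$ and $n=2m-1$. On $\C^{2m+1}$ consider
\[\la a,b\ra=\sum_{j=0}^{2m}(-1)^j\binom{2m}{j}a_jb_{2m-j},\qquad \nu(z)=(1,z,\dots,z^{2m}).\]
Then $\la\nu(z),\nu(t)\ra=(z-t)^{2m}$. Define $p$ by $\la p,\nu(z)\ra=1-z^{2m-1}$. Only its components of index $1$ and $2m$ are non-zero, so $p$ is null. Complete $p$ to a basis satisfying \eqref{eq-gram}, and declare this basis real. Then $\nu/(z^{2m-1}-1)=\hat f_0$ for a rational curve $f_0$ in $\C^n$. For $c\in\C^n$ take
\[f=f_0-c,\qquad g_1=\dots=g_k=0 .\]
These are data of order $k$, and $x$ is not totally isotropic because $\la\nu^{(m)},\nu^{(m)}\ra\ne0$.

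The curve $\hat f$ is the image of $\hat f_0$ under a complex isometry fixing $p$. So $E_-,E,E_+$ are osculating spaces of a rational normal curve of degree $2m$. In particular $\deg E=(k+1)(2m-k)=(k+1)(k+4)$, and on all of $S^2$
\[L=E\oplus E^\perp,\qquad\ker\dd L=E_-\oplus E_+^\perp .\]
The hyperplane $p^\perp$ meets the curve in $2m$ distinct points, one of them $z=\infty$. It therefore contains no tangent line, and $p\notin E_+^\perp$ everywhere. Since $E\subset E_+^\perp$, it follows that $(p,0)\notin L$ and $(0,p)\notin\ker\dd L$.

Let $A_\pm(z)=\{w\ |\ \hat w\in E_\pm(z)\}$, computed for $c=0$. Then $A_+(z)$ is an affine subspace of $\C^n$ of dimension $k+1$. The set $A_-(z)$ is empty or affine of dimension $k-1$. If $\ker\dd L(z)$ contains a line of $\Sigma$, then for some $w\in A_-(z)$ the vector $w-c$ is Hermitian orthogonal to the direction of $A_+(z)$. For fixed $z$ this confines $c$ to an affine subspace of complex dimension $n-2$. As $z$ varies, these subspaces fill the smooth image of a manifold of real dimension $2n-2$. So for almost every $c$, Theorem \ref{thm-sphere} gives an immersion with energy $2\pi\deg L=4\pi\deg E$.

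Finally, $E(0)$ and $E(\infty)$ are dually paired. Hence so are $E(z_1)$ and $E(z_2)$ for generic $z_1,z_2$. By Theorem \ref{thm-main}(3), any data for an open piece of the surface have order at least $k$.
\end{proof}

For $k=0$ this is a sphere of energy $16\pi$ in $S^3$, as in \cite{Bryant}. A minimal surface is locally given by data of order $0$, so the last two theorems imply the following.

\begin{corollary}
A Willmore two-sphere in $S^n$ with $\WW<40\pi$ is totally isotropic or M\"obius equivalent to a minimal surface in $\R^n$. The constant $40\pi$ is optimal for every $n\ge5$.
\end{corollary}

\section{Curves of self-dual lattices and proofs of the main results}

We first study single lattices, and then the curve of lattices of a Willmore surface. The last two subsections prove Theorems \ref{thm-main} and \ref{thm-sphere}.

\subsection{Self-dual lattices}

Let $\rho_0$ be an isometric involution of $\R^{n+2}_1$ which reverses the time orientation. Put $\mu=\lambda^2$ and
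\[\HH=\{\sigma\in\C^{n+2}[\lambda,\lambda^{-1}]\ |\ \sigma(-\lambda)=\rho_0\sigma(\lambda)\},\qquad\sigma^*(\lambda)=\overline{\sigma(1/\bar\lambda)} .\]
This is a free module of rank $n+2$ over $\C[\mu,\mu^{-1}]$, and inner products of its elements lie in this ring. A basis of $\HH$ evaluates to a basis of $\C^{n+2}$ at every $\lambda\ne0$.

A \emph{lattice} is a finitely generated $\C[\mu]$-submodule which generates $\HH$. Equivalently, it is the $\C[\mu]$-span of a basis of $\HH$. The dual of a lattice $\Lambda$ is $\Lambda^\vee=\{\sigma\ |\ \la\sigma,\Lambda\ra\subset\C[\mu]\}$. Duality exchanges sums and intersections. For a self-dual lattice $\Lambda$ put
\[\Lambda_{[j]}=\Lambda\cap\mu^j\Lambda^* .\]
This space is stable under the antilinear involution $\sigma\mapsto\mu^j\sigma^*$, and
\begin{equation}\label{eq-degree}
\la\Lambda_{[i]},\Lambda_{[j]}\ra\subset\C[\mu]\cap\mu^{i+j}\C[\mu^{-1}].
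\end{equation}
Thus these inner products are constant if $i+j=0$, and zero if $i+j<0$.

A basis $\bp,\be_1,\dots,\be_n,\bq$ of $\Lambda$ is called \emph{standard} if it has the Gram matrix \eqref{eq-gram} and
\[\bp^*=\mu\bp,\qquad\be_i^*=\be_i,\qquad\bq^*=\mu^{-1}\bq .\]
In that case
\begin{equation}\label{eq-standard}
\Lambda_{[-3]}=0,\qquad\Lambda_{[-1]}=\C\bp,\qquad\Lambda_{[0]}=\Span_\C\{\bp,\mu\bp,\be_1,\dots,\be_n\}.
\end{equation}

\begin{lemma}\label{lem-standard}
A self-dual lattice with $\Lambda_{[-3]}=0$ has a standard basis.
\end{lemma}
\begin{proof}
By the Birkhoff--Grothendieck theorem \cite{Gro}, there are a basis $b_i$ of $\Lambda$ and integers $d_1\ge\dots\ge d_{n+2}$ such that the $\mu^{d_i}b_i$ form a $\C[\mu^{-1}]$-basis of $\Lambda^*$. Then
\[\Lambda_{[j]}=\Span_\C\{\mu^lb_i\ |\ 0\le l\le d_i+j\},\]
so $\Lambda$ determines the $d_i$. The dual basis has the exponents $-d_i$. Hence the list $(d_i)$ is symmetric about $0$.

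The values of $\Lambda_{[-1]}$ at $\lambda=1$ form an isotropic subspace which is stable under conjugation. In Lorentzian signature such a subspace has dimension at most one. So at most one $d_i$ is positive, and the list is $(d,0,\dots,0,-d)$. By hypothesis $d\le2$.

If $d=0$, then $\Lambda_{[0]}$ contains some $\sigma=\sigma^*$ with $\sigma(1)$ timelike, and $\la\sigma,\sigma\ra$ is constant. If $d=2$, then a non-zero multiple $\sigma$ of $\mu b_1$ is null and satisfies $\sigma=\sigma^*$. In both cases $\sigma(\lambda)$, $|\lambda|=1$, is a path of non-zero real causal vectors. This contradicts $\sigma(-1)=\rho_0\sigma(1)$. Hence $d=1$.

Choose a generator $\bp$ of $\Lambda_{[-1]}$ with $\bp^*=\mu\bp$, and a $*$-stable complement of $\Span\{\bp,\mu\bp\}$ in $\Lambda_{[0]}$. By \eqref{eq-degree}, this complement is orthogonal to $\bp$ and has constant inner products. At $\lambda=1$ it is a real complement of $\bp(1)$ in $\bp(1)^\perp$. So it has an orthonormal basis $\be_i=\be_i^*$.

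The elements $\bp,\be_i,b_{n+2}$ form a basis of $\Lambda$. By self-duality there is $b\in\Lambda$ with $\la b,\bp\ra=-1$ and $\la b,\be_i\ra=0$. Put $\bq=b+\frac12\la b,b\ra\bp$. Then $\bp,\be_i,\bq$ have the Gram matrix \eqref{eq-gram}, and so they form a basis of $\Lambda$. The Gram matrix determines $\bq$ from $\bp$ and the $\be_i$, and $\mu\bq^*$ satisfies the same conditions. Thus $\bq^*=\mu^{-1}\bq$.
\end{proof}

Call two self-dual lattices $\Lambda,\Gamma$ \emph{adjacent} if $\la\Lambda,\Gamma\ra\subset\mu^{-1}\C[\mu]$. This is equivalent to $\mu\Gamma\subset\Lambda\subset\mu^{-1}\Gamma$, and it implies
\begin{equation}\label{eq-adjacent}
\mu\Gamma_{[-3]}\subset\Lambda_{[-1]},\qquad\mu\Lambda_{[-3]}\subset\Gamma_{[-1]} .
\end{equation}

Suppose that $\Gamma$ has a standard basis. Sending $p,\epsilon_i,q$ to $\bp,\be_i,\bq$ identifies $\C^{n+2}[\mu,\mu^{-1}]$ isometrically with $\HH$, and $\C^{n+2}[\mu]$ with $\Gamma$. All expansions in powers of $\mu$ refer to this identification. Under it, $p^*=\mu p$ and $q^*=\mu^{-1}q$. Evaluation at $\lambda=1$ becomes evaluation at $\mu=1$, up to a fixed Lorentz transformation.

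For an isotropic subspace $E\subset\C^{n+2}$ with a skew form $\beta$, put
\[\Lambda(E,\beta)=\{\mu^{-1}e+v\ |\ e\in E,\ v\in\C^{n+2},\ \la v,\cdot\ra=\beta(e,\cdot)\text{ on }E\}+\mu\Gamma .\]
This is the classical description of a maximal isotropic subspace by a subspace and a two-form, compare \cite{Che}. For $w\in\C^n$ put
\[\xi_w=\mu^{-1}\hat w+(\bar w+|w|^2p)+\tfrac\mu2\la\bar w,\bar w\ra p .\]
Then $\xi_w^*=\mu\xi_w$, and the value of $\xi_w$ at $\mu=1$ is $\hat x$, where $x=w+\bar w$.

\begin{lemma}\label{lem-adjacent}\
\begin{enumerate}
\item The self-dual lattices adjacent to $\Gamma$ are exactly the $\Lambda(E,\beta)$.
\item Such a lattice $\Lambda$ has a standard basis if and only if $\mu^{-1}p\notin\Lambda$.
\item If $E,\beta,w$ come from Weierstrass data at a point of $M^\circ$, then $\Lambda=\Lambda(E,\beta)$ has a standard basis and $\Lambda_{[-1]}=\C\xi_w$.
\end{enumerate}
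\end{lemma}
\begin{proof}
(1) For $\sigma=\mu^{-1}e+v+\cdots$ and $\sigma_1=\mu^{-1}e_1+v_1+\cdots$ we have
\begin{equation}\label{eq-residue}
\la\sigma,\sigma_1\ra=\mu^{-2}\la e,e_1\ra+\mu^{-1}\big(\la v,e_1\ra+\la e,v_1\ra\big)+\cdots .
\end{equation}
The coefficient of $\mu^{-1}$ is a non-degenerate form on $\mu^{-1}\Gamma/\mu\Gamma$. The lattices in question correspond to its $\mu$-stable isotropic subspaces of dimension $n+2$. Each $\Lambda(E,\beta)$ is of this kind. Conversely, given $\Lambda$, let $E$ be the set of leading coefficients $e$. By \eqref{eq-residue}, $E$ is isotropic and $\beta(e,e_1)=\la v,e_1\ra=-\la e,v_1\ra$ is a well-defined skew form. So $\Lambda\subset\Lambda(E,\beta)$, and equality holds by dimension.

(2) If $\Lambda_{[-3]}\ne0$, then \eqref{eq-adjacent} gives $\mu^{-1}p\in\Lambda$. If $\mu^{-1}p\in\Lambda$, then $\mu^{-1}p=\mu^{-3}(\mu^{-1}p)^*$ lies in $\Lambda_{[-3]}$. Now use \eqref{eq-standard} and Lemma \ref{lem-standard}.

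(3) Since $\la p,\hat f\ra\ne0$, we have $p\notin E$, so (2) applies. The vector $\hat f+\sum a_j\hat f^{(j)}\in E$ is null, so it equals $\hat w$. The condition $\xi_w\in\Lambda$ therefore reads $\la\bar w+|w|^2p,e_1\ra=\beta(\hat w,e_1)$ for $e_1\in E$. For $e_1=\hat w$ both sides vanish. For $e_1=\hat f^{(i)}$ with $1\le i\le k$, it is \eqref{eq-linear}. Hence $\xi_w=\mu^{-1}\xi_w^*\in\Lambda_{[-1]}$.
\end{proof}

\subsection{The curve of lattices of a Willmore surface}

A family of lattices $\Lambda(z)$ is called \emph{holomorphic} if all its members lie between two fixed lattices and form a holomorphic subbundle of the finite-dimensional quotient. Sections are understood to take values in a finite-dimensional subspace of $\HH$.

Suppose that the $\Lambda(z)$ are self-dual and that $\mu\partial_z$ preserves sections of $\Lambda$. Then $\mu\partial_z$ induces a bundle endomorphism $\eta$ of $\Lambda/\mu\Lambda$. The inner product at $\mu=0$ is non-degenerate on this quotient. So
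\[\omega(\sigma,\sigma_1)=\la\mu\sigma_z,\sigma_1\ra|_{\mu=0}\]
has the same rank as $\eta$. It is skew because $\partial_z\la\sigma,\sigma_1\ra$ is a polynomial in $\mu$. If $\Lambda=\Lambda(E,\beta)$, then for meromorphic sections
\begin{equation}\label{eq-omega}
\omega(\sigma,\sigma_1)=\la e',v_1\ra+\la v',e_1\ra .
\end{equation}
If moreover $e',e_1'\in E$, this becomes
\begin{equation}\label{eq-omega2}
\omega(\sigma,\sigma_1)=\beta(e,e_1)'-\beta(e',e_1)-\beta(e,e_1').
\end{equation}

Now let $y:M\to S^n$ be a Willmore immersion of finite uniton type. Take $\rho_0=\rho(z_0)$, and let $\psi_a$ be a local real orthonormal frame of $V^\perp$. By \eqref{eq-sym}, the elements
\begin{equation}\label{eq-basis}
\lambda^{-1}\Phi Y,\quad\lambda^{-1}\Phi Y_\zb,\quad\Phi\psi_a,\quad\lambda\Phi Y_z,\quad\lambda\Phi N
\end{equation}
lie in $\HH$. Their Gram matrix is constant and invertible, so they span a self-dual lattice $\Lambda^y(z)$. It does not depend on the coordinate or the frame, because
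\[\Lambda^y=\Phi\big(\lambda^{-1}P+V^\perp[\mu]+\lambda V[\mu]\big),\qquad P=\Span\{Y,Y_\zb\}.\]

\begin{lemma}\label{lem-curve}
The family $\Lambda^y$ is holomorphic and stable under $\mu\partial_z$. The endomorphism $\eta$ has rank two and isotropic image. Each $\Lambda^y(z)$ has a standard basis. The line $\Lambda^y_{[-1]}$ is not annihilated by $\eta$, and its value at $\lambda=1$ is $y$.
\end{lemma}
\begin{proof}
Use \eqref{eq-structure} with $\lambda^{-1}\kappa$ and $\lambda\bar\kappa$ in place of $\kappa$ and $\bar\kappa$. The $\zb$-derivatives of all the elements \eqref{eq-basis} lie in $\Lambda^y$. So do the $z$-derivatives of all but the first two, and
\[\eta(\lambda^{-1}\Phi Y)=\lambda\Phi Y_z,\qquad\eta(\lambda^{-1}\Phi Y_\zb)=\tfrac12\lambda\Phi N .\]
A standard basis consists of $\bp=\lambda^{-1}\Phi Y$, $\bq=\lambda\Phi N$, the $\Phi\psi_a$, and the real and imaginary parts of $2\lambda\Phi Y_z$ with respect to $*$.
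\end{proof}

Let $\KK$ be the field of meromorphic functions on $M$. When we work over $\KK$, a holomorphic family of lattices stands for its module of meromorphic sections in $\KK\otimes\HH$. We will use the following fact: a subspace of $\KK^r$ which is closed under differentiation is spanned by constant vectors. To see this, differentiate its reduced row echelon basis.

\begin{lemma}\label{lem-centre}
There is a self-dual lattice $\Gamma$ which is adjacent to $\Lambda^y(z)$ for all $z\in M$.
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda^y$. The sum $\Delta=\sum_z\Lambda(z)$ is a lattice, because $y$ is of finite uniton type. Over $\KK$ put
\[T_j=\Delta\cap\mu^{-j}\Lambda,\qquad U_j=T_j+\mu\Delta .\]
Then $\Lambda\subset U_0\subset U_1\subset U_2\subset\Delta$. If $U_j$ is closed under differentiation, then it is constant and contains every $\Lambda(z)$, so it equals $\Delta$.

Suppose that $U_2\ne\Delta$. Then for $j=0,1,2$ there is $t_j\in T_j$ with $t_j'\notin U_j$. The three elements $\mu^{j+1}t_j'=\mu(\mu^jt_j)'$ represent vectors in the image of $\eta$, which has dimension two. So for some $i\le2$ there is a relation
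\[\mu^{i+1}t_i'+\sum_{j>i}c_j\mu^{j+1}t_j'\in\mu\Lambda,\qquad c_j\in\KK .\]
Divide by $\mu^{i+1}$. Since all $t_j'$ lie in $\Delta$, the result lies in $\Delta\cap\mu^{-i}\Lambda=T_i$, and it differs from $t_i'$ by an element of $\mu\Delta$. So $t_i'\in U_i$, a contradiction.

Hence $\Delta=T_2+\mu\Delta$. Iterating gives $\Delta=T_2+\mu^r\Delta$ for all $r$, and so $\Delta=T_2$. Thus $\mu^2\Delta\subset\Lambda(z)$ for generic $z$, and by continuity for all $z$. It follows that the lattice $J=\mu\Delta$ satisfies $J\subset J^\vee$. Put $\Gamma=J+(\Lambda(z_0)\cap J^\vee)$. Then
\[\Gamma^\vee=J^\vee\cap(\Lambda(z_0)+J)=\Gamma,\]
and $\mu\Lambda(z)\subset J\subset\Gamma$ for all $z$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}(2)]
Write $\Lambda=\Lambda^y$. Among the lattices $\Gamma$ of Lemma \ref{lem-centre}, choose one for which $\dim_\KK\Lambda/(\Lambda\cap\Gamma)$ is least. If $\Gamma_{[-3]}\ne0$, then $\Lambda_{[-1]}$ is constant by \eqref{eq-adjacent}, and so is $y$. Hence $\Gamma$ has a standard basis.

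By Lemma \ref{lem-adjacent}, $\Lambda=\Lambda(E,\beta)$ over $\KK$, with $E\cong\Lambda/(\Lambda\cap\Gamma)$. Since $y$ is not constant, $E\ne0$. Let $\dim E=k+1$.

\emph{Step 1: $E$ contains no non-zero constant vector.} Suppose $c\in E$ is one, and put $\Gamma_1=\Lambda(\C c,0)$. Since $c\perp E$, \eqref{eq-residue} shows that $\Gamma_1$ is adjacent to every $\Lambda(z)$. An element $\mu^{-1}e+v+\cdots$ of $\Lambda$ with $e\in\KK c$ satisfies $\la v,c\ra=\beta(e,c)=0$, so it lies in $\Gamma_1$. Thus $\dim\Lambda/(\Lambda\cap\Gamma_1)\le k$, against the choice of $\Gamma$.

\emph{Step 2: $E$ is an osculating space.} The form $\omega$ has rank two, so $\omega=\theta_1\wedge\theta_2$. By \eqref{eq-omega} its restriction to $\Lambda\cap\Gamma$ is zero. So we may assume that $\theta_1$ vanishes on $\Lambda\cap\Gamma$. Then $\theta_1$ is a non-zero linear form on $E$. Let $E_{k-1}$ be its kernel, and put $E_k=E$.

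We have $\omega(\sigma,\sigma_1)=0$ whenever $e,e_1\in E_{k-1}$. Take $e_1=0$ and $v_1\in E^\perp$ arbitrary in \eqref{eq-omega}. This shows that $e'\in E$ for all $e\in E_{k-1}$. Then \eqref{eq-omega2} shows that \eqref{eq-leibniz} holds on $E_{k-1}$.

Suppose that $E_j\ne0$ is a hyperplane in $E_{j+1}$ and that $E_j'\subset E_{j+1}$. Differentiation induces a $\KK$-linear map $E_j\to E_{j+1}/E_j$, which is non-zero by Step 1. Let $E_{j-1}$ be its kernel. Descending in this way we reach a line $E_0=\KK F$, and $E_j=\Span\{F,\dots,F^{(j)}\}$ for $j\le k$. By Step 1 again, $F^{(k+1)}\notin E$.

\emph{Step 3: the data.} We have $\mu\sigma'=e'+O(\mu)$, and the image of $\eta$ is isotropic. So $\la e',e'\ra=0$ for all $e\in E$. Hence $\la F^{(j)},F^{(j)}\ra=0$ for $0\le j\le k+1$.

If $\la F,p\ra\equiv0$, then $p\in E^\perp\subset\Lambda$. Then $p$ spans $\Lambda_{[-1]}$ and $y$ is constant, which is impossible. So we may rescale $F$ to have $F=\hat f$ with $f$ meromorphic. The vectors $\hat f,\dots,\hat f^{(k+1)}$ are independent, and by \eqref{eq-iso} they span an isotropic space. This space does not contain $p$, since $\la p,\hat f\ra=-1$. So $f',\dots,f^{(k+1)}$ are independent.

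Thus $f$ and $g_i=\beta(\hat f^{(i-1)},\hat f^{(i)})$ are Weierstrass data of order $k$. By \eqref{eq-leibniz}, the form they define through \eqref{eq-beta} is $\beta$. So $\Lambda(z)=\Lambda(E(z),\beta(z))$ for generic $z$, and by continuity on $M^\circ$. Lemma \ref{lem-adjacent}(3) gives $\Lambda_{[-1]}=\C\xi_w$. Evaluating at $\lambda=1$ we get $y=[\hat x]$, up to a fixed Lorentz transformation. The statement on spheres follows from Lemma \ref{lem-finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(1) and (3)]
Let $\rho_0$ be $-1$ on $\Span\{p,q\}$ and $+1$ on $\R^n$. Let $\Gamma$ be the lattice with standard basis $\lambda^{-1}p,\epsilon_i,\lambda q$. On $M^\circ$ put $\Lambda=\Lambda(E,\beta)$ and $\xi=\xi_w$. For $|\lambda|=1$, the value of $\lambda\xi$ at $\lambda$ is the lift $\hat x_\lambda$ of $x_\lambda=\lambda^{-1}w+\lambda\bar w$.

The family $\Lambda$ is holomorphic. For a section $\sigma$ we have $\mu\sigma_z=e_z+O(\mu)$ with $e_z\in E_+\subset E^\perp$. So $\mu\sigma_z\in\Lambda$, and $\eta$ has isotropic image. By \eqref{eq-leibniz} and \eqref{eq-omega2}, $\omega$ restricts to zero on the hyperplane $\{e\in E_-\}$. So $\eta$ has rank at most two. Applying $*$, we see that $\partial_z$ and $\mu^{-1}\partial_\zb$ preserve sections of $\Lambda^*$. Hence $\mu\partial_z$ and $\partial_\zb$ map sections of $\Lambda_{[j]}$ to sections of $\Lambda_{[j+1]}$.

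\emph{Step 1: conformality and isotropy.} The elements $\partial_z^i(\mu\xi)$ lie in $\Gamma\cap\Lambda^*$, so their inner products do not depend on $\mu$. Comparing $\mu=1$ with $\mu=0$ gives
\begin{equation}\label{eq-compare}
\la\partial_z^i\hat x,\partial_z^j\hat x\ra=\la\partial_z^i(\mu\xi),\partial_z^j(\mu\xi)\ra=\la\partial_z^i\hat w,\partial_z^j\hat w\ra .
\end{equation}
Since $\hat w_z\in E_+$ is null, every $x_\lambda$ is weakly conformal.

Put $a_0=1$, and let $l$ be the largest index with $a_l\not\equiv0$. Then $\partial_z^i\hat w$ is $a_l\hat f^{(l+i)}$ plus a combination of lower derivatives of $\hat f$. By \eqref{eq-iso} and \eqref{eq-compare}, $x$ is totally isotropic if and only if all derivatives of $\hat f$ are null. By \eqref{eq-iso} and Taylor's formula, this means that $f'$ lies in a fixed isotropic subspace.

The case $i=1$ shows that $w_z\not\equiv0$. The vectors $w_z$ and $w_\zb$ lie in the isotropic space $\Span\{f',\dots,f^{(k+1)}\}$, so $|x_z|^2=|w_z|^2+|w_\zb|^2$. Thus $x$ is not constant. It is real analytic by Cramer's rule.

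\emph{Step 2: the Willmore equation.} We work near a point $z_0$ where $\dd x\ne0$. Both $\mu\xi_z$ and $\xi_\zb$ lie in $\Lambda_{[0]}$, so $\la\mu\xi_z,\xi_\zb\ra$ does not depend on $\lambda$. Hence there is a function $h>0$, independent of $\lambda$, such that $Y=\lambda\sigma$ with $\sigma=h\xi$ is the canonical lift of $x_\lambda$ for all $|\lambda|=1$. In this step and the next, $N,s,\kappa,D,\tau$ refer to $x_\lambda$. They are Laurent polynomials in $\lambda$, and complex conjugation on $|\lambda|=1$ is given by $*$.

By \eqref{eq-structure},
\[s=4\mu^{-1}\la\mu\sigma_{zz},\mu\sigma_{z\zb}\ra,\qquad\la\kappa,\bar\kappa\ra=\mu^{-1}\la\mu\sigma_{z\zb},\mu\sigma_{z\zb}\ra .\]
The elements $\mu\sigma_{zz}$ and $\mu\sigma_{z\zb}$ lie in $\Gamma$. Their constant terms lie in $E_++\C\hat f^{(k+2)}$ and in $E_+$ respectively. By \eqref{eq-iso}, both $s$ and $\la\kappa,\bar\kappa\ra$ are therefore polynomials in $\mu$. The second is real on the circle, so it does not depend on $\lambda$. Since $\mu\sigma_{zz}$ and $\sigma_{z\zb}$ lie in $\Lambda^*$, we also have $s\in\C[\mu^{-1}]$. So $s$ does not depend on $\lambda$ either.

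It follows that the four elements
\begin{equation}\label{eq-four}
\lambda^{-1}Y,\qquad\lambda^{-1}Y_\zb,\qquad\lambda Y_z,\qquad\lambda N=2\mu\sigma_{z\zb}+2\la\kappa,\bar\kappa\ra\mu\sigma
\end{equation}
lie in $\Lambda$. Their Gram matrix is constant and invertible, so they are independent modulo $\mu\Lambda$. The normal projection
\[\Pi\zeta=\zeta+\la\zeta,N\ra Y+\la\zeta,Y\ra N-2\la\zeta,Y_z\ra Y_\zb-2\la\zeta,Y_\zb\ra Y_z\]
preserves $\Lambda$ and commutes with $*$.

The map $\eta$ sends the first two elements of \eqref{eq-four} to $\lambda Y_z$ and $\frac12\lambda N$. These span its image, because its rank is at most two. So every section $\zeta$ of $\Lambda$ satisfies $\mu\zeta_z\in\C\lambda Y_z+\C\lambda N+\mu\Lambda$, and hence
\begin{equation}\label{eq-normal}
\Pi\zeta_z\in\Lambda .
\end{equation}
Now $\lambda^{-1}\bar\kappa=\Pi\sigma_{\zb\zb}$ lies in $\Lambda$. Applying \eqref{eq-normal} twice gives $\lambda^{-1}\tau\in\Lambda$. By the Codazzi equation $\tau^*=\tau$, so $\lambda^{-1}\tau\in\Lambda_{[-1]}$. By \eqref{eq-degree}, $\tau$ is null. A real null normal vector is zero, so every $x_\lambda$ is Willmore.

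\emph{Step 3: comparison with $\Lambda^y$.} By Lemma \ref{lem-adjacent}(3) and \eqref{eq-standard}, $\Lambda_{[0]}$ has constant dimension $n+2$, so it is a smooth bundle. Its real part is positive semi-definite, and its radical is $\Span\{\sigma,\mu\sigma\}$. The projection $\Pi$ preserves $\Lambda_{[0]}$. By \eqref{eq-degree}, its kernel there is $\Span\{\sigma,\mu\sigma,\mu\sigma_z,\sigma_\zb\}$. So $\Pi\Lambda_{[0]}$ has a smooth orthonormal frame $\psi_a=\psi_a^*$, $1\le a\le n-2$. Together with \eqref{eq-four}, this frame is a basis of $\Lambda$.

By \eqref{eq-normal}, and since $\partial_z$ preserves $\Lambda^*$, both $D_z\psi_a$ and $\lambda\kappa=\Pi(\lambda Y_z)_z$ lie in $\Lambda_{[0]}$. So $\la D_z\psi_a,\psi_b\ra$ and $\lambda\la\kappa,\psi_a\ra$ do not depend on $\lambda$.

Let $\mathcal F_\lambda=(Y,Y_z,Y_\zb,N,\psi_a)$, and let $\Phi$ be the extended solution of $y=[\hat x]$ based at $z_0$. We have shown that $\mathcal F_\lambda$ and $\Phi_\lambda\mathcal F_1$ satisfy the same structure equations. Hence
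\[\mathcal F_\lambda=\gamma(\lambda)\Phi_\lambda\mathcal F_1,\qquad\gamma(\lambda)=\mathcal F_\lambda(z_0)\mathcal F_1(z_0)^{-1}.\]
The loop $\gamma$ is an orthogonal Laurent polynomial, real on the circle. So $y$ is of finite uniton type near $z_0$, and $x_\lambda$ is its associated family up to M\"obius transformations.

Moreover, $\gamma$ carries the basis \eqref{eq-basis} to the above basis of $\Lambda$. So it is an isomorphism between the two modules $\HH$ which preserves inner products and $*$, and near $z_0$
\begin{equation}\label{eq-same}
\gamma\Lambda^y(z)=\Lambda(E(z),\beta(z)).
\end{equation}
By \eqref{eq-residue}, the rank of the pairing of $E(z_1)$ with $E(z_2)$ is then the rank of the coefficient of $\mu^{-2}$ in the pairing of $\Lambda^y(z_1)$ with $\Lambda^y(z_2)$. The latter is a M\"obius invariant of $y$. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm-sphere}}

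We keep the notation of the last proof and identify $(e,v)$ with $\mu^{-1}e+v$. Then $L=\Lambda/\mu\Gamma$. The extension of $L$ extends $\Lambda$ to a holomorphic family on $S^2$. By continuity, in any local coordinate $z$, the lattices are self-dual, $\mu\partial_z$ preserves sections, and the skew endomorphism $\eta$ has isotropic image. In particular $\eta^2=0$.

\smallskip
(1) Let $(p,0)\notin L(z)$. By Lemma \ref{lem-adjacent}(2), $\Lambda(z)_{[-1]}$ is a line. The points of $\Sigma$ are represented by the $\xi_w$ and by $p$. If one of these lies in $\Lambda(z)$, then it spans $\Lambda(z)_{[-1]}$. This gives uniqueness.

On $M^\circ$, existence is Lemma \ref{lem-adjacent}(3). Passing to a limit, $L(z)$ contains a line of the closure of $\Sigma$. The additional points of this closure have the form $[tp,p]$ with $t\ne0$. If $(tp,p)\in L(z)$, then multiplication by $\mu$ gives $(0,p)\in L(z)$. So $(p,0)\in L(z)$, which was excluded.

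\smallskip
(2) For a section $\sigma$ of $\Lambda$, the class of $\sigma$ lies in $\ker\dd L$ exactly when $\sigma_z\in\Lambda$, that is, when $\eta\sigma=0$.

Suppose that the two conditions hold. Then $\Lambda_{[-1]}$ has constant dimension one, so locally it has a smooth generator $\sigma$ with $\sigma^*=\mu\sigma$. By \eqref{eq-standard}, $\sigma(1)\ne0$. Hence $y=[\sigma(1)]$ is a smooth weakly conformal extension of $[\hat x]$. If $\dd y=0$ at some point, then $\sigma_z(1)\in\C\sigma(1)$ there. Since $\mu\sigma_z\in\Lambda_{[0]}$, \eqref{eq-standard} gives $\mu\sigma_z\in\Span\{\sigma,\mu\sigma\}$. So $\eta\sigma\in\C\sigma$, and $\eta^2=0$ forces $\eta\sigma=0$. This contradicts the second condition. Thus $y$ is an immersion.

Conversely, suppose that $[\hat x]$ extends to an immersion $y$ of $S^2$. It is conformal and Willmore by continuity. By Lemmas \ref{lem-finite} and \ref{lem-curve}, $\Lambda^y$ is a holomorphic family on $S^2$. So \eqref{eq-same} holds on all of $S^2$ by the identity theorem. The two conditions now follow from Lemma \ref{lem-curve} and Lemma \ref{lem-adjacent}(2).

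\smallskip
(3) For a holomorphic family of lattices on $S^2$, let $c_1$ be the Chern number of its quotient by a fixed lattice contained in all its members. This does not depend on the fixed lattice. By \eqref{eq-same}, $c_1(\Lambda^y)=-\deg L$. In the module $\HH$ belonging to $y$, put
\[\Lambda^+=\Phi\big(V^\perp[\mu]+\lambda V[\mu]\big),\qquad\Lambda^-=\Phi\big(\lambda^{-1}V[\mu^{-1}]+\mu^{-1}V^\perp[\mu^{-1}]\big).\]
Then $\HH=\Lambda^+\oplus\Lambda^-$, the family $\Lambda^+$ is holomorphic, and $\Lambda^y/\Lambda^+\cong P$. The line bundle $\C Y$ is trivial and $P/\C Y\cong T^{0,1}S^2$. So
\[c_1(\Lambda^y)=c_1(\Lambda^+)-2 .\]

Let $Q$ be the projection onto $\Lambda^+$ along $\Lambda^-$. Choose fixed lattices $J_1\subset\mu\Lambda^+$ and $J_2\supset\mu^{-1}\Lambda^+$. Then $Q$ acts on the finite-dimensional space $J_2/J_1$ with image $\Lambda^+/J_1$. The Chern--Weil formula gives
\[c_1(\Lambda^+)=\frac1\pi\int_{S^2}\tr\big(Q[Q_z,Q_\zb]\big)\,\dd u\,\dd v .\]
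Since $\Lambda^+$ is holomorphic, $Q_\zb Q=0$. So for a section $\zeta=\Phi(\psi+O(\lambda))$ of $\Lambda^+$, with $\psi\in V^\perp$,
\[[Q_z,Q_\zb]\zeta=Q\,\partial_\zb\big((1-Q)\zeta_z\big)=Q\,\partial_\zb(\lambda^{-1}\Phi B_z\psi)=\Phi B_\zb B_z\psi .\]
By \eqref{eq-structure}, $B_\zb B_z\psi=-2\la\psi,\kappa\ra\bar\kappa$. So the trace is $-2\la\kappa,\bar\kappa\ra$. With \eqref{eq-energy} we obtain
\[\deg L=2+\frac2\pi\int_{S^2}\la\kappa,\bar\kappa\ra\,\dd u\,\dd v=\frac{\WW(y)}{2\pi}.\]

Finally, each $L(z)$ is a maximal isotropic subspace of $\C^{2n+4}$ for the form $\la v,e_1\ra+\la e,v_1\ra$. On the variety of such subspaces, the Pl\"ucker line bundle is the square of the Pfaffian (pure spinor) line bundle (\cite{Che}, \cite[Chapter 12]{PS}). Hence $\deg L$ is even. \qed

\end{document}
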